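\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage{hyperref}

\DeclareMathOperator{\Um}{Um}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\height}{height}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title[Monic inversion for projective modules]{Monic inversion for unimodular elements, direct summands and cancellation of projective modules}
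\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\noindent{\it Mathematics Subject Classification: 13C10, 13B25, 19A13.}

\vskip3mm

\noindent{\it Key words: unimodular elements, monic inversion, transvections, projective modules.}

\begin{abstract}
Let $R$ be any commutative ring, $f\in R[X]$ a monic polynomial and $M,P$ finitely generated projective $R[X]$-modules with $\rank M<\rank P$. We prove that $M$ is a direct summand of $P$ if $M_f$ is a direct summand of $P_f$. In particular $P$ has a unimodular element if $P_f$ has one, which answers a question of Roitman. In equal rank we prove that $M\cong P$ if some isomorphism $M_f\to P_f$ has a determinant that is an isomorphism over $R[X]$. As an application, if $R$ has finite dimension and $S=R[X_1,\dots,X_n]$, then projective $S$-modules of rank greater than $\dim(S)-n$ have unimodular elements and are cancellative.
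\end{abstract}

\section{Introduction}

An element of a projective module $P$ is unimodular if some linear form takes the value $1$ on it. We write $\Um(P)$ for the set of such elements. The module $P$ is cancellative if every projective module stably isomorphic to $P$ is isomorphic to $P$.

By the theorems of Serre and Bass, a projective module over a noetherian ring $R$ has a unimodular element and is cancellative once its rank exceeds $\dim(R)$. The same rank suffices over $R[X]$ by Plumstead \cite{plum}, and over polynomial and Laurent polynomial rings in several variables by \cite{br}, \cite{blr}, \cite{rao} and \cite{lind}. Heitmann \cite{heit} removed the noetherian hypothesis from the theorems of Serre and Bass. Gupta \cite{gupta} then treated $S=R[X]$ and $S=R[X,1/X]$ for non-noetherian $R$, in rank at least $\dim(S)$.

Monic polynomials play a central part in this subject, because inverting them lowers the dimension by one. For freeness nothing is lost in doing so: by the affine Horrocks theorem, a projective $R[X]$-module $P$ is free if $P_f$ is free for a monic $f$. The corresponding problem for unimodular elements goes back to Roitman \cite{roit}.

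\begin{question}{\rm(Roitman)}\label{Q}
Let $P$ be a projective $R[X]$-module and $f\in R[X]$ a monic polynomial. If $P_f$ has a unimodular element, must $P$ have one?
\end{question}

Roitman proved this for local $R$. Bhatwadekar, Lindel and Rao (\cite{blr}, \S 5) showed that it is enough to find a unimodular element of $P/XP$. Bhatwadekar and Sridharan \cite{bs} used Euler classes to give a positive answer when $R$ is noetherian, contains an infinite field and $\rank P=\dim(R)$. Keshari and Zinna \cite{kz} extended this to several variables. For other special cases see \cite{br0}, \cite{bhat}. As far as we know, the general question has remained open, even for modules extended from $R$.

We answer it for all commutative rings and all ranks. The free summand of rank one may moreover be replaced by any projective module.

\begin{theorem}{\rm(Theorem \ref{main})}\label{A}
Let $R$ be a ring, $f\in R[X]$ a monic polynomial and $M,P$ projective $R[X]$-modules of ranks $m,r$.
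\begin{itemize}
\item[1.] Suppose $m<r$ and $M_f$ is isomorphic to a direct summand of $P_f$. Then $M$ is isomorphic to a direct summand of $P$, and every split injection $M/XM\to P/XP$ lifts to a split injection $M\to P$.
\item[2.] Suppose $m=r$ and let $\delta:\wedge^rM\to\wedge^rP$ be an isomorphism. If $\delta_f$ is the determinant of an isomorphism $M_f\to P_f$, then $\delta$ is the determinant of an isomorphism $M\to P$.
\end{itemize}
\end{theorem}

\begin{corollary}{\rm(Corollaries \ref{cor1}, \ref{cor2})}\label{B}
Let $P,P'$ be projective $R[X]$-modules and $f$ a monic polynomial.
\begin{itemize}
\item[1.] If $P_f$ has a unimodular element, then so does $P$, and the map $\Um(P)\to\Um(P/XP)$ is surjective.
\item[2.] If $P$ has a direct summand of rank one and $P_f\cong P'_f$, then $P\cong P'$.
\item[3.] $P$ and $P_f$ have the same minimal number of generators.
\end{itemize}
\end{corollary}

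One of the two ingredients is a local global principle. It resembles Quillen's patching theorem \cite{qu}, but neither module has to be extended from $R$, even locally.

\begin{theorem}{\rm(Corollary \ref{transport})}\label{C}
Let $M,P$ be projective $R[X]$-modules with $\rank M<\rank P$. Suppose that $M_\fm$ is isomorphic to a direct summand of $P_\fm$ for every maximal ideal $\fm$ of $R$. Then every split injection $M/XM\to P/XP$ lifts to a split injection $M\to P$. In equal rank the same holds for isomorphisms with a prescribed determinant.
\end{theorem}

Corollary \ref{B} makes induction on the number of variables as easy for splitting and cancellation as it is for freeness. This gives the following.

\begin{theorem}{\rm(Theorem \ref{several})}\label{D}
Let $R$ be a ring of finite dimension and let $S$ be $R[X_1,\dots,X_n]$ or $R[X_1,\dots,X_n,Y^{\pm1}]$. Let $N$ be the total number of variables. Then every projective $S$-module of rank $r>\dim(S)-N$ has a unimodular element and is cancellative.
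\end{theorem}

Theorem \ref{several} answers Questions 4.9 and 5.4 of \cite{gupta} when at most one variable is inverted. We do not settle them for two or more inverted variables.

Section 2 collects elementary lemmas. In section 3 we prove Theorem \ref{C}, using Quillen's method of clearing denominators and the transvections of Lindel \cite{lind}. Section 4 treats Theorem \ref{A} for local rings and for extended modules. The extended case is the heart of the matter. There we patch local solutions that are compatible with the given splitting at $X=\infty$, by means of an explicit homotopy (Proposition \ref{homotopy}). In section 5 we combine these results and give the applications.

{\bf Throughout, rings are commutative with identity and need not be noetherian, and projective modules are finitely generated.}

\section{Preliminaries}

Let $P$ be an $R[X]$-module, $C$ an $R$-algebra and $c\in C$. We write $P(c)$ for the base change of $P$ along the homomorphism $R[X]\to C$, $X\mapsto c$, and use the same notation for elements and maps. For a prime $\fp$ of $R$ we put $P_\fp=P\otimes_RR_\fp$.

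A map of projective modules is surjective, or a split injection, if and only if it is surjective, or injective, over every residue field. All idempotents of $R[X]$ lie in $R$. After writing $R$ as a finite product we may therefore assume that given projective $R[X]$-modules have constant rank.

The first two lemmas are versions of Quillen's argument in \cite{qu}.

\begin{lemma}\label{dilate}
Let $C$ be a ring, $g\in C$ and $F_1,\dots,F_l\in C[T,Z_1,\dots,Z_n]$. Let $z\in C^n$ and $z(T)\in C_g[T]^n$ satisfy
$$F_i(0,z)=0,\qquad F_i(T,z(T))=0,\qquad z(0)=z/1 .$$
Then there are $k\geq1$ and $\tilde z(T)\in z+gTC[T]^n$ such that $\tilde z(T)$ localizes to $z(g^kT)$ and $F_i(g^kT,\tilde z(T))=0$ for all $i$.
\end{lemma}

\begin{proof}
For large $k$ the vector $z(g^kT)$ is the image of some $\tilde z(T)\in z+gTC[T]^n$. Each $F_i(g^kT,\tilde z(T))$ lies in $TC[T]$ and is killed by a power $g^j$. Now replace $T$ by $g^jT$.
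\end{proof}

\begin{lemma}\label{patch}
Let $D$ be a module over a ring $C$ and let $Cs+Cs'=C$. Let $n_0\in D_{s'}$, $n_1\in D_s$ and $n(T)\in D_{ss'}[T]$ satisfy $n(0)=n_0$ and $n(1)=n_1$ in $D_{ss'}$. Then there are $n\in D$ and $c\in C$ such that
$$n=n(c)\ \text{ in } D_{ss'},\qquad n\in n_0+sD_{s'}\ \text{ in }D_{s'},\qquad n\in n_1+s'D_s\ \text{ in }D_s .$$
\end{lemma}

\begin{proof}
Write $n(T)=n(0)+Tn'(T)=n(1)+(1-T)n''(T)$. Take $k$ so large that $s^kn'(T)$ comes from $D_{s'}[T]$ and $s'^kn''(T)$ comes from $D_s[T]$. Choose $c\in s^{k+1}C$ with $1-c\in s'^{k+1}C$. Then $n(c)$ is the image of an element of $n_0+sD_{s'}$ and also of an element of $n_1+s'D_s$. These two elements patch to give $n$.
\end{proof}

The next lemma is essentially (\cite{lind}, Lemma 1.1). We denote the elementary matrices by $E_{ij}(\lambda)$ and the group they generate by $\E_r$.

\begin{lemma}\label{lindel}
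Let $\fa$ be an ideal of $R$ and $P$ a projective $R[X]$-module of rank $r$. Suppose that $b_1,\dots,b_r\in P$ reduce to a basis of $P/\fa P$. Then there are $d\in1+\fa[X]$ and $\phi_1,\dots,\phi_r\in P^*$ such that the $b_i$ form a basis of $P_d$, $\phi_i(b_i)=d$, and $\phi_j(b_i)=0$ for $i\neq j$.
\end{lemma}

\begin{proof}
By Nakayama's lemma the $b_i$ generate $P_d$ for some $d\in1+\fa[X]$. As $P$ has rank $r$, they form a basis of $P_d$. Clear denominators in the dual basis and replace $d$ by a power.
\end{proof}

For $i\ne j$ and any scalar $\lambda$, the transvection $1+\lambda b_i\phi_j$ is an automorphism of determinant one, also after base change. Where $d$ is invertible, its matrix is $E_{ij}(\lambda d)$.

\begin{lemma}\label{gauss}
Let $U$ be an $r\times m$ matrix over a ring $C$. Assume that $m<r$, or that $m=r$ and $\det U=1$. Suppose that, after a permutation of the rows, the $m$ leading principal minors of $U$ are units. Then $U=\Gamma J$, where $\Gamma\in\E_r(C)$ and $J$ consists of the first $m$ columns of the identity matrix.
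\end{lemma}

\begin{proof}
Up to signs, a permutation of the rows is a product of elementary row operations. Gaussian elimination then brings $U$ to the form $\Lambda J$ with $\Lambda$ diagonal and invertible. We have $\det\Lambda=1$ if $m=r$, and we can arrange this by choosing the last entry of $\Lambda$ if $m<r$. By Whitehead's lemma $\Lambda\in\E_r(C)$.
\end{proof}

The last two results of this section are needed only for the applications. For the first see (\cite{lam}, Chapter V, \S 2).

\begin{theorem}{\rm(Affine Horrocks theorem)}\label{horrocks}
A projective $R[X]$-module $P$ is free if $P_f$ is free for some monic polynomial $f$.
\end{theorem}

\begin{lemma}\label{dimension}
Let $R$ be a ring of finite dimension and let $S$ be $R[X_1,\dots,X_n]$ or $R[X_1,\dots,X_n,Y^{\pm1}]$, with $n\ge1$. Let $S'$ be obtained from $S$ by inverting the monic polynomials in $R[X_1]$. Then $\dim(S')\leq\dim(S)-1$.
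\end{lemma}

\begin{proof}
The ring $S$ has finite dimension. Let $\mathfrak P$ be a prime of $S$ of height $\dim(S)$, let $\fp=\mathfrak P\cap R$, and let $N$ be the number of variables. By (\cite{bmrh}, Theorem 1),
$$\height\mathfrak P=\height(\fp S)+\height(\mathfrak P/\fp S)\leq\height(\fp S)+N .$$
A prime $\fp'\supsetneq\fp$ would give a prime of $S$ of height at least $\height(\fp'S)+N>\height\mathfrak P$. So $\fp$ is maximal. By the Nullstellensatz $S/\mathfrak P$ is algebraic over $R/\fp$. Hence $\mathfrak P$ contains a monic polynomial in $R[X_1]$ and does not survive in $S'$.
\end{proof}

\section{Lifting by transvections}

In this section $M$ and $P$ are projective $R[X]$-modules of constant ranks $m$ and $r$, with $1\le m\leq r$. When $m=r$ we also fix an isomorphism $\delta:\wedge^rM\to\wedge^rP$.

\begin{definition}{\rm(Admissible map, State, Path)}\label{state}
Let $C$ be an $R$-algebra and $c\in C$. A homomorphism $u:M(c)\to P(c)$ is admissible if $m<r$ and $u$ is a split injection, or if $m=r$ and $\wedge^ru=\delta(c)$. The pair $(c,u)$ is then called a state over $C$.

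For $g\in C$, a path of speed $g$ from $(c,u)$ is an admissible map $u(T):M(c+gT)\to P(c+gT)$ over $C[T]$ with $u(0)=u$. To move by $\lambda\in C$ along this path is to pass to the state $(c+g\lambda,u(\lambda))$.

An element $s\in R$ is called a speed if every state over every $R$-algebra has a path of speed $s$.
\end{definition}

Present $M$ and $P$ as images of idempotent matrices over $R[X]$. A homomorphism $M(c)\to P(c)$ is then a matrix subject to finitely many polynomial equations, and the condition on its determinant is also of this kind. Let $\cC$ be the $R$-algebra generated by an element $x$ and the entries of two matrices, subject to the equations which say that the first matrix is a map $M(x)\to P(x)$, of determinant $\delta(x)$ if $m=r$, and that the second is a left inverse of it. We obtain a state over $\cC$ from which every state arises by base change. We call it the universal state.

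\begin{lemma}\label{slow}
Let $(c,u)$ be a state over $C$ and $g\in C$. Suppose that over $C_g$ it has a path $u(T)$ of speed $1$. Then, for some $k\ge1$, it has a path of speed $g^k$ over $C$ which localizes to $u(g^kT)$.
\end{lemma}

\begin{proof}
Lemma \ref{dilate} gives a homomorphism $\tilde u(T):M(c+g^kT)\to P(c+g^kT)$, with the required determinant if $m=r$. It localizes to $u(g^kT)$ and is congruent to $u$ modulo $gT$. So it is injective over every residue field of $C[T]$.
\end{proof}

\begin{lemma}\label{ideal}
The speeds form an ideal of $R$.
\end{lemma}

\begin{proof}
Let $s,s'$ be speeds and $a,a'\in R$. Regard a given state over $C$ as a state over $C[T]$. Move it by $aT$ along a path of speed $s$, and move the result by $a'T$ along a path of speed $s'$. We obtain a path of speed $as+a's'$.
\end{proof}

The following proposition is the main step of this section.

\begin{proposition}\label{key}
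Let $\fa$ be an ideal of $R$ consisting of speeds, and let $e:M\to P$ be admissible. Suppose that $M$ and $P/e(M)$ become free over $(R/\fa)[X]$. Then $1$ is a speed.
\end{proposition}

\begin{proof}
Use $e$ to write $P=M\oplus Q$. Choose $b_1,\dots,b_m\in M$ and $b_{m+1},\dots,b_r\in Q$ which reduce to bases modulo $\fa$. Let $d$ and $\phi_j$ be as in Lemma \ref{lindel}. For a state $(c,u)$ over $C$, let $[u]$ be the $r\times m$ matrix of $u$ over $C/\fa C$ in the bases $b_i(c)$. Call a path $u(T)$ \emph{horizontal} if $[u(T)]=[u]$. For a permutation $w$ of the rows, let $\Delta_w$ denote the product of the $m$ leading principal minors of the permuted matrix.

\smallskip
\noindent{\bf Step 1:} {\it For each $w$ there is an integer $N_w$ such that every state $(c,u)$ has a horizontal path whose speed is congruent to $\Delta_w([u])^{N_w}$ modulo $\fa$.}

It suffices to treat the universal state $(x,u)$. Over $\cC_{d(x)}$ the map $u$ has a matrix $U$ in the bases $b_i(x)$, and $\det U=1$ if $m=r$. Write $\Delta_w(U)=g_0/d(x)^l$ and put $g=g_0d(x)$. Since $d\equiv1$ modulo $\fa$, the element $g$ reduces to $\Delta_w([u])$.

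Over $\cC_g$, Lemma \ref{gauss} gives $U=\prod_\nu E_{i_\nu j_\nu}(\lambda_\nu)\cdot J$. Put
$$u(T)=\prod_\nu\Big(1+\frac{\lambda_\nu}{d(x)}\,b_{i_\nu}(x+T)\,\phi_{j_\nu}(x+T)\Big)\circ e(x+T).$$
This is a path of speed $1$ over $\cC_g$. Modulo $\fa$ its factors have the constant matrices $E_{i_\nu j_\nu}(\lambda_\nu)$ and $J$, so it is horizontal.

Lemma \ref{slow} gives a path $\tilde u(T)$ of speed $g^k$ over $\cC$. The matrix $[\tilde u(T)]-[u]$ is divisible by $T$ and is killed by some power $g^j$. Hence $\tilde u(g^jT)$ is a horizontal path of speed $g^{k+j}$.

\smallskip
\noindent{\bf Step 2:} {\it Every state $(c,u)$ over an $R$-algebra $C$ has a path of speed $1$.}

The matrix $[u]$ has rank $m$ over every residue field of $C/\fa C$. Therefore the elements $\Delta_w([u])$ generate the unit ideal. Choose $\mu_w\in C$ with
$$\sum_w\mu_w\,\Delta_w([u])^{N_w}\equiv1\pmod{\fa C}.$$
Regard $(c,u)$ as a state over $C[T]$. For each $w$ in turn, move the current state by $\mu_wT$ along the path given by Step 1. These paths are horizontal, so every state we meet has the same matrix $[u]$. The speed used for $w$ is thus congruent to $\Delta_w([u])^{N_w}$, whatever moves came before it.

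We arrive at a state $(c',u')$ over $C[T]$ which equals $(c,u)$ at $T=0$ and satisfies
$$c+T-c'=T\sum_ia_ih_i,\qquad a_i\in\fa,\quad h_i\in C[T].$$
Each $a_i$ is a speed. For each $i$ in turn, move by $Th_i$ along a path of speed $a_i$. The result is a state $(c+T,u'')$ with $u''(0)=u$.
\end{proof}

\begin{theorem}\label{lg}
Suppose that there is an admissible map $M_\fm\to P_\fm$ for every maximal ideal $\fm$ of $R$. Then $1$ is a speed.
\end{theorem}

\begin{proof}
Let $\fs$ be the ideal of speeds. Assume $\fs\neq R$, and let $\fp$ be a prime minimal over $\fs$. The ideal $\fa=\fs R_\fp$ consists of speeds for the modules $M_\fp,P_\fp$ over $R_\fp[X]$. The maximal ideal of $R_\fp/\fa$ is nil. So projective $(R_\fp/\fa)[X]$-modules are free, because they are free modulo the nilradical.

By Proposition \ref{key}, the universal state has a path of speed $1$ over $\cC\otimes_RR_\fp$. This path and a left inverse of it involve finitely many coefficients and equations. Hence such a path exists over $\cC_a$ for some $a\in R\setminus\fp$. By Lemma \ref{slow} the universal state has a path of speed $a^k$. Thus $a^k\in\fs\subset\fp$, a contradiction.
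\end{proof}

\begin{corollary}\label{transport}
Under the hypothesis of Theorem \ref{lg} the following hold.
\begin{itemize}
\item[1.] Let $C$ be an $R$-algebra and $c,c'\in C$. If there is an admissible map $M(c)\to P(c)$, then there is an admissible map $M(c')\to P(c')$.
\item[2.] Every admissible map $M/XM\to P/XP$ lifts to an admissible map $M\to P$.
\end{itemize}
\end{corollary}

\begin{proof}
For the first statement, move by $c'-c$ along a path of speed $1$. For the second, take a path of speed $1$ from the given state $(0,u)$ over $R$, and put $T=X$.
\end{proof}

\section{Existence of direct summands}

We now prove the local case and the extended case of Theorem \ref{A}, first for $m<r$ and then for $m=r$.

If $M_f$ is isomorphic to a direct summand of $P_f$, then after clearing denominators and replacing $f$ by a power we have maps
\begin{equation}\label{data}
y:M\to P,\qquad\psi:P\to M,\qquad\psi y=f\cdot1_M .
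\end{equation}
The next lemma adapts Roitman's argument for local rings \cite{roit}.

\begin{lemma}\label{local}
Assume $1\le m<r$ and \eqref{data} with $f$ monic, and let $\fm$ be a maximal ideal of $R$. Then there is $\chi:P\to M$ with the following property. For each sufficiently large $k$ there is $s\in R\setminus\fm$ such that $X^k\psi+\chi$ is surjective over $R_s[X]$.
\end{lemma}

\begin{proof}
The ring $(R/\fm)[X]$ is a principal ideal domain. Choose bases of $P/\fm P$ and $M/\fm M$ in which the $m\times r$ matrix of $\psi$ vanishes outside the positions $(i,i)$. Let $\chi$ lift the matrix with entry $1$ in the positions $(i,i+1)$, $1\leq i\leq m$, and $0$ elsewhere. Modulo $\fm$, the columns $2,\dots,m+1$ of $X^k\psi+\chi$ form a triangular matrix with ones on the diagonal. So the cokernel $K$ of $X^k\psi+\chi$ satisfies $K=\fm K$.

The module $K$ is killed by
$$\det\big((X^k\psi+\chi)y\big)=\det(X^kf+\chi y)=(X^kf)^m+\sum_{i=1}^ma_i\,(X^kf)^{m-i},$$
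where the $a_i\in R[X]$ do not depend on $k$. For large $k$ this polynomial is monic. Then $K$ is a finite $R$-module, and Nakayama's lemma gives $s$.
\end{proof}

We turn to extended modules. Let $V,W$ be projective $R$-modules of ranks $r>m\ge1$, and put $t=1/X$. For an $R$-algebra $C$ write
$$H_C=\Hom(V,W)\otimes_RC,\qquad\cE_C=\End(W)\otimes_RC .$$
Fix a Laurent polynomial $y\in\Hom(W,V)[t,t^{-1}]$.

\begin{definition}{\rm(Normalized surjection)}\label{normal}
Let $\cA(C)$ be the set of those $\theta\in H_C[t,t^{-1}]$ which are surjective as maps of $C[t,t^{-1}]$-modules and satisfy
$$\theta y\in1+t\,\cE_C[t].$$
We call $\theta\in\cA(C)$ special if $\theta=t^k\rho$ for some integer $k$ and some $\rho\in H_C[X]$ which is surjective as a map of $C[X]$-modules.
\end{definition}

Lemma \ref{local} will provide special elements locally on $R$. The following proposition allows us to patch them.

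\begin{proposition}\label{homotopy}
Let $\theta_0,\theta_1\in\cA(C)$ with $\theta_0$ special. Then some element of $\cA(C[T])$ equals $\theta_0$ at $T=0$ and $\theta_1$ at $T=1$.
\end{proposition}

\begin{proof}
Write $\theta_0=t^k\rho$. Replacing $y$ by $t^ky$ and $\theta_i$ by $t^{-k}\theta_i$, we may assume $\theta_0=\rho$. Choose a right inverse $v$ of $\rho$ over $C[X]$. Let $\ell\geq1$ bound the degrees of $\rho$ and $v$ in $X$. For a Laurent series in $t$, let $\ord$ denote the lowest exponent that occurs.

\smallskip
\noindent{\bf Step 1:} {\it We move $y$ close to $v$.}

The element $\rho y$ is invertible in $\cE_C[[t]]$, and
$$y(\rho y)^{-1}=v+q$$
for a Laurent series $q$ with $\rho q=0$. For each $N\geq1$ there is a Laurent polynomial $q_N$ with $\rho q_N=0$ and $\ord(q-q_N)\geq N$. Indeed, truncate $q$ at order $N+2\ell$ and apply $1-v\rho$.

The map $\alpha=1+q_N\rho$ is an automorphism of $V\otimes_RC[t,t^{-1}]$, with inverse $1-q_N\rho$, and $\rho\alpha=\rho$. Put $\theta=\theta_1\alpha$, which is again surjective. Since $\ord q_N\geq\min(\ord q,0)$, there is $\kappa\geq0$, \emph{independent of $N$}, such that $\ord\theta\geq-\kappa$. We now fix $N>\kappa+3\ell$. With $\varepsilon=q-q_N$ we have
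\begin{equation}\label{close}
\alpha^{-1}y=(v+\varepsilon)(\rho y),\qquad\ord\varepsilon\geq N .
\end{equation}
Hence $\theta(v+\varepsilon)=(\theta_1y)(\rho y)^{-1}$ lies in $1+t\cE_C[[t]]$. As $\ord(\theta\varepsilon)\geq1$, it follows that
$$a:=\theta v\in1+t\,\cE_C[t].$$

\noindent{\bf Step 2:} {\it We write down a homotopy from $\rho$ to $\theta$.}

Let $h=\det a\in1+tC[t]$ and write $h=1-tb$ with $b\in C[t]$. Put
$$\theta_+=(1-h)^{\kappa+1}\theta,\qquad w=\sum_{i=0}^{\kappa}(1-h)^i\theta .$$
Then $\theta_+\in tH_C[t]$, $\ord w\geq-\kappa$ and $\theta=\theta_++hw$. For a polynomial in $t$, let a tilde denote the substitution $t\mapsto Tt$. Over $C[T][t,t^{-1}]$ define
\begin{align*}
\chi&=\tilde\theta_++T\,\tilde h\,w,\\
p&=X+(1-T)\,\tilde b\,(1-\tilde h)^N,\\
\Theta&=\chi+\big(\tilde a-\chi\,v(p)\big)\,\rho(p).
\end{align*}
Here $v(p)$ and $\rho(p)$ are obtained by substituting $p$ for $X$ in the polynomials $v$ and $\rho$.

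At $T=0$ we have $\chi=0$, $p=X$ and $\tilde a=1$, so $\Theta=\rho$. At $T=1$ we have $\chi=\theta$, $p=X$ and $\tilde a=\theta v$, so $\Theta=\theta$. Since $\rho(p)v(p)=1$, we also have
\begin{equation}\label{value}
\Theta\,v(p)=\tilde a .
\end{equation}

\noindent{\bf Step 3:} {\it $\Theta$ is surjective.}

By \eqref{value}, $\Theta$ is surjective wherever $\tilde h=\det\tilde a$ is invertible. It remains to look at $B=C[T][t,t^{-1}]/(\tilde h)$. In $B$ we have $Tt\,\tilde b=1$. So $X=T\tilde b$, and
$$p=T\tilde b+(1-T)\tilde b=\tilde b=(Tt)^{-1}.$$
Thus there is a $C$-algebra homomorphism $C[t,t^{-1}]\to B$ with $t\mapsto Tt$ and $X\mapsto p$. It kills $h$, so it sends $\theta$ to $\tilde\theta_+$, which equals $\chi$ over $B$. It sends $v$ to $v(p)$, and therefore the relation $a=\theta v$ becomes $\tilde a=\chi\,v(p)$. Hence, over $B$, the map $\Theta=\chi$ is a base change of the surjection $\theta$.

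\smallskip
\noindent{\bf Step 4:} {\it $\Theta\alpha^{-1}$ lies in $\cA(C[T])$.}

We have $\ord(p-X)\geq N$. Therefore $\ord(v-v(p))\geq N-\ell$ and $\ord\Theta\geq-\kappa-2\ell$. By \eqref{value} and the choice of $N$,
$$\Theta(v+\varepsilon)=\tilde a+\Theta\big(v-v(p)\big)+\Theta\varepsilon\ \in\ 1+t\,\cE_{C[T]}[[t]].$$
By \eqref{close}, the Laurent polynomial $\Theta\alpha^{-1}y$ then lies in $1+t\cE_{C[T]}[t]$. Finally, $\Theta\alpha^{-1}$ equals $\rho\alpha^{-1}=\rho$ at $T=0$ and $\theta\alpha^{-1}=\theta_1$ at $T=1$.
\end{proof}

\begin{theorem}\label{extended}
Let $V,W$ be projective $R$-modules of ranks $r>m\geq1$ and $f\in R[X]$ a monic polynomial. If $W[X]_f$ is isomorphic to a direct summand of $V[X]_f$, then $W$ is isomorphic to a direct summand of $V$.
\end{theorem}

\begin{proof}
Choose $y,\psi$ as in \eqref{data} for $M=W[X]$ and $P=V[X]$. Define $\cA$ using $y'=t^{\deg f}y$, so that $\psi y'\in1+t\cE_R[t]$.

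Let $\fm$ be a maximal ideal of $R$. Take $\chi$ as in Lemma \ref{local}, and take $k$ so large that also $t^k\chi y'\in t\cE_R[t]$. Then $t^k(X^k\psi+\chi)$ is a special element of $\cA(R_s)$ for some $s\notin\fm$. Special elements remain special after localization. So we can find $s_1,\dots,s_n$ with sum $1$ such that each $\cA(R_{s_j})$ contains a special element.

As in \cite{gupta}, we induct on the partial sums $a_j=s_1+\dots+s_j$. We claim that $\cA(R_{a_j})\neq\emptyset$. This is clear for $j=1$. For $j>1$ put $C=R_{a_j}$, $s=a_{j-1}$ and $s'=s_j$, so that $Cs+Cs'=C$. By induction there is $\theta_1\in\cA(C_s)$, and there is a special $\theta_0\in\cA(C_{s'})$. Proposition \ref{homotopy} joins them by some $\Theta(T)\in\cA(C_{ss'}[T])$.

Consider the $C$-module
$$D=\{\theta\in H_C[t,t^{-1}]:\theta y'\in t\,\cE_C[t]\}.$$
It is the kernel of a linear map, so its formation commutes with flat base change. Apply Lemma \ref{patch} to $\theta_0-\psi$, $\theta_1-\psi$ and $\Theta(T)-\psi$. We obtain $\theta\in\psi+D$ and $c\in C$ such that $\theta=\Theta(c)$ over $C_{ss'}$, $\theta\equiv\theta_0$ modulo $s$, and $\theta\equiv\theta_1$ modulo $s'$. So $\theta$ is surjective over every residue field of $C[t,t^{-1}]$, and $\theta\in\cA(C)$. This proves the claim.

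Since $a_n=1$, there is an element of $\cA(R)$. Its value at $t=1$ is a surjection $V\to W$.
\end{proof}

We now prove the analogues of Lemma \ref{local} and Theorem \ref{extended} in equal rank.

\begin{lemma}\label{localiso}
Let $(R,\fm)$ be local and let $M,P$ be projective $R[X]$-modules of rank $r$. Let $\delta:\wedge^rM\to\wedge^rP$ be an isomorphism and $f$ a monic polynomial. Suppose $y:M_f\to P_f$ has determinant $\delta_f$. Then some isomorphism $M\to P$ has determinant $\delta$.
\end{lemma}

\begin{proof}
Let $k=R/\fm$ and let a bar denote reduction modulo $\fm$. Take $b_i,\phi_j,d$ for $P$ and $\fa=\fm$ as in Lemma \ref{lindel}. Choose an isomorphism $\bar e:\bar M\to\bar P$ of determinant $\bar\delta$. The matrix of $\bar y\bar e^{-1}$ lies in $\SL_r(k[X]_{\bar f})=\E_r(k[X]_{\bar f})$. It therefore lifts to a product of transvections $1+\lambda b_i\phi_j$ of $P_f$, and we may assume $\bar y=\bar e$.

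Replace $f$ by a power so that $fy(M)\subset P$. Put $n=\deg f$ and $K=P/fy(M)$. The zeroth Fitting ideal of $K$ is $(f^r)$, so $K$ is finitely presented over $R$. Moreover $\Tor_1^R(K,k)=\ker(\bar f\bar e)=0$. Hence $K$ is a free $R$-module. As $\bar K=\bar P/\bar f\bar P$, the elements $X^jb_i$ with $0\leq j<n$ form a basis of $K$.

Express the $X^nb_i$ in this basis. We obtain a matrix
$$Z=X^nI_r+(\text{terms of lower degree})$$
whose columns generate the kernel of the surjection $R[X]^r\to K$ given by the $b_i$. Comparing Fitting ideals gives $\det Z=f^r$. The leading principal minors of $Z$ are monic. Let $F$ be their product. By Lemma \ref{gauss},
$$\Gamma:=f^{-1}Z=\prod_\nu E_{i_\nu j_\nu}(\lambda_\nu),\qquad\lambda_\nu\in R[X]_F .$$

Let $B$ be the localization of $R[X]$ at $1+FR[X]$. Since $F$ is monic and $d\equiv1$ modulo $\fm$, the element $d$ is a unit modulo every power of $F$, and is a unit of $B$. Identify $P\otimes B$ with $B^r$ by means of the $b_i$. Then $y(M\otimes B)=\Gamma B^r$ inside $B_F^r$.

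Choose $d'\in R[X]$ with $dd'\equiv1$ modulo $F^N$, and consider the automorphism
$$\alpha=\prod_\nu(1+\lambda_\nu d'\,b_{i_\nu}\phi_{j_\nu})$$
of $P_F$. Its matrix over $B_F$ is $\Gamma'=\prod_\nu E_{i_\nu j_\nu}(\lambda_\nu dd')$. For large $N$, the matrix $\Gamma^{-1}\Gamma'$ has entries in $B$ and is the identity modulo $F$, so it lies in $\GL_r(B)$. Thus the isomorphism $\alpha^{-1}y:M_F\to P_F$ carries $M\otimes B$ onto $P\otimes B$. By patching it comes from an isomorphism $M\to P$. The determinant is $\delta$, because this holds after inverting the non-zero divisor $F$.
\end{proof}

\begin{proposition}\label{extendediso}
Let $V,W$ be projective $R$-modules of rank $r$, let $\delta:\wedge^rW\to\wedge^rV$ be an isomorphism, and let $f$ be monic. If some $y:W[X]_f\to V[X]_f$ has determinant $\delta$, then some isomorphism $W\to V$ has determinant $\delta$.
\end{proposition}

\begin{proof}
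Put $t=1/X$ and $h=t^{\deg f}f\in1+tR[t]$. Use $y$ to patch $W[t]_t$ and $V[t]_h$ over $R[t]_{th}$. This gives a projective $R[t]$-module $G$ with $G_t=W[t]_t$ and $G(0)=V$. The identity over $R[t]_t$ and $\delta$ over $R[t]_h$ patch to an isomorphism $\delta':\wedge^rW[t]\to\wedge^rG$ with $\delta'(0)=\delta$.

The identity $W[t]_t\to G_t$ has determinant $\delta'_t$, and $t$ is a monic polynomial in $R[t]$. By Lemma \ref{localiso}, the hypothesis of Theorem \ref{lg} holds for $W[t]$, $G$ and $\delta'$. The identity is an admissible map at $t=1$. By Corollary \ref{transport} there is an admissible map at $t=0$, which is what we need.
\end{proof}

\section{Main results}

We use the notation of section 3. The following is Theorem \ref{A}, in which the case $m=0$ is trivial.

\begin{theorem}\label{main}
Let $f\in R[X]$ be monic, and suppose there is an admissible map $M_f\to P_f$. Then there is an admissible map $M\to P$, and every admissible map $M/XM\to P/XP$ lifts to one.
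\end{theorem}

\begin{proof}
The hypothesis of Theorem \ref{lg} holds, by Lemma \ref{local} if $m<r$ and by Lemma \ref{localiso} if $m=r$. Put $W=M/XM$ and $V=P/XP$. Apply Corollary \ref{transport}(1) with $C=R[X]_f$, $c=X$ and $c'=0$. We obtain an admissible map
$$W[X]_f\longrightarrow V[X]_f .$$
By Theorem \ref{extended} if $m<r$, and by Proposition \ref{extendediso} if $m=r$, there is an admissible map $W\to V$. By Corollary \ref{transport}(2), every such map lifts to an admissible map $M\to P$.
\end{proof}

We can now answer Question \ref{Q}.

\begin{corollary}\label{cor1}
Let $P$ be a projective $R[X]$-module and $f$ a monic polynomial. If $P_f$ has a unimodular element, then $P$ has a unimodular element and the map $\Um(P)\to\Um(P/XP)$ is surjective.
\end{corollary}

\begin{proof}
We may assume that $P$ has constant rank. In rank at least two, take $M=R[X]$ in Theorem \ref{main}. In rank one, $P$ is free by Theorem \ref{horrocks}.
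\end{proof}

\begin{corollary}\label{cor2}
Let $P,P'$ be projective $R[X]$-modules and $f$ a monic polynomial.
\begin{itemize}
\item[1.] If $P$ has a direct summand of rank one and $P_f\cong P'_f$, then $P\cong P'$.
\item[2.] If $P_f$ is generated by $n$ elements, then so is $P$.
\end{itemize}
\end{corollary}

\begin{proof}
We may assume that the ranks are constant. For the first statement, write $P=Q\oplus L$ with $L$ of rank one. By Theorem \ref{main}, $P'\cong Q\oplus L'$ for some $L'$ of rank one. Taking determinants gives $L_f\cong L'_f$. Theorem \ref{horrocks}, applied to $L'\otimes L^{-1}$, shows that $L\cong L'$.

For the second statement, $P_f$ is a direct summand of $R[X]_f^n$. Apply Theorem \ref{main} if $\rank P<n$, and Theorem \ref{horrocks} if $\rank P=n$.
\end{proof}

Our last application uses two known results. By Heitmann \cite{heit}, a projective module over any ring $A$ has a unimodular element and is cancellative if its rank exceeds $\dim(A)$. By Gupta (\cite{gupta}, Theorems 1.1, 1.3), a projective $A[Y^{\pm1}]$-module $P$ of rank at least $\dim(A[Y^{\pm1}])$ has a unimodular element and is cancellative, and $\Um(P)\to\Um(P/(Y-1)P)$ is surjective.

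\begin{theorem}\label{several}
Let $R$ be a ring of finite dimension and let $S$ be $R[X_1,\dots,X_n]$ or $R[X_1,\dots,X_n,Y^{\pm1}]$. Let $N$ be the total number of variables. Let $I$ be the ideal generated by $X_1,\dots,X_n$ and, in the second case, $Y-1$. If $P$ is a projective $S$-module of rank $r>\dim(S)-N$, then the following hold.
\begin{itemize}
\item[1.] $P$ has a unimodular element, and $\Um(P)\to\Um(P/IP)$ is surjective.
\item[2.] $P$ is cancellative.
\end{itemize}
\end{theorem}

\begin{proof}
Put $R_0=R$, and let $R_i$ be obtained from $R_{i-1}[X_i]$ by inverting all monic polynomials. Let $S_i=R_i[X_{i+1},\dots,X_n]$, with $Y^{\pm1}$ adjoined in the second case. Then $S_0=S$, and $S_i$ is obtained from $S_{i-1}$ by inverting polynomials that are monic in $X_i$. Lemma \ref{dimension} gives $\dim(S_n)\leq\dim(S)-n$. So $r>\dim(S_n)$ in the first case, and $r\geq\dim(S_n)$ with $S_n=R_n[Y^{\pm1}]$ in the second. By the results just quoted, $P\otimes S_n$ has a unimodular element and is cancellative.

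A unimodular element of $P\otimes S_i$ exists already after inverting one polynomial of $S_{i-1}$ that is monic in $X_i$. By Corollary \ref{cor1} and descending induction, every $P\otimes S_i$ has a unimodular element. In particular $P$ has one.

Let $P'$ be stably isomorphic to $P$. Then $P'\otimes S_n\cong P\otimes S_n$. By Corollary \ref{cor2}(1) and the same induction, $P'\cong P$.

It remains to prove surjectivity. Each $P/(X_1,\dots,X_i)P$ has a unimodular element. Applying Corollary \ref{cor1} $n$ times, we see that $\Um(P)\to\Um(P/(X_1,\dots,X_n)P)$ is surjective. In the second case we have $r\geq\dim(S)-n\geq\dim(R[Y^{\pm1}])$, so Gupta's theorem deals with the remaining variable.
\end{proof}

If $R$ is noetherian, then $\dim(S)-N=\dim(R)$. For polynomial rings the proof above then deduces the theorems of Bhatwadekar--Roy \cite{br} and Rao \cite{rao} directly from those of Serre and Bass.

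Two questions are left open. By Corollary \ref{cor2}, the first concerns only modules with no direct summand of rank one.

\begin{question}
Let $P,P'$ be projective $R[X]$-modules with $P_f\cong P'_f$ for a monic $f$. Is $P\cong P'$, without any condition on determinants?
\end{question}

\begin{question}
Does the first assertion of Theorem \ref{A}(1) hold over $R[X,1/X]$, when the highest and the lowest coefficients of $f$ are both $1$?
\end{question}

\end{document}
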